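\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nnz}{nnz}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\avg}{\overline{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Grothendieck's Semidefinite Program and the Cut Norm in Nearly-Linear Time: A Stochastic Multiplicative Gradient Method}
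\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cut norm of a matrix, the quantum bias of an XOR game, and the maximum cut of a graph are all computed or approximated through Grothendieck's semidefinite program. Existing nearly-linear-time solvers for this program have an additive error proportional to the sum of the absolute values of the entries. For a signed $n\times n$ matrix, that sum can exceed the optimal value by a factor of $\sqrt n$. Existing solvers with a relative error guarantee for signed matrices have a polynomial overhead in the dimension.

We solve the program to relative error $\eps$, for every real $m\times n$ matrix, with $O(\eps^{-2}\log^4((m+n)/\eps))$ matrix-vector products. The algorithm returns both a primal and a dual solution. It is a multiplicative gradient method that draws one Gaussian vector per iteration, and its analysis builds on the two-sided curvature condition of Chu and Li for log-homogeneous functions. As a consequence, the cut norm can be approximated within the Alon--Naor ratio $0.56$ in nearly-linear time and polylogarithmic depth. To our knowledge, no constant ratio was previously achievable in nearly-linear time. For the Max-Cut relaxation on a graph with edge set $E$, we improve the running time $\widetilde O(|E|\eps^{-3.5})$ of Lee and Padmanabhan to $\widetilde O(|E|\eps^{-2})$.
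\end{abstract}

\section{Introduction}
\label{sec:intro}

For a matrix $A\in\R^{m\times n}$, \emph{Grothendieck's semidefinite program} (SDP) is
\begin{equation}
\label{eq:sdp}
\SDP(A)\coloneqq\max\sum_{i=1}^m\sum_{j=1}^n A[i,j]\ip{a_i}{b_j},
\end{equation}
where the maximum is over unit vectors $a_i$ and $b_j$ of any common dimension. We begin with three problems that lead to it.

\begin{enumerate}
\item The \emph{cut norm} and the closely related $\infty\to1$ norm are
\[
\norm{A}_{\square}\coloneqq\max_{I,J}\Bigl|\sum_{i\in I,\,j\in J}A[i,j]\Bigr|,
\qquad
\norm{A}_{\infty\to1}\coloneqq\max_{x\in\{\pm1\}^m,\ y\in\{\pm1\}^n}x^\top Ay .
\]
The cut norm underlies weak regularity partitions and approximation schemes for dense graphs \cite{FK}. Alon and Naor \cite{AN} approximated both norms within the ratio $0.56$ by solving \eqref{eq:sdp} and rounding the solution.

\item In a two-player \emph{XOR game}, $A[i,j]$ is the probability of the question pair $(i,j)$ multiplied by the sign of the correct answer. The optimal bias of entangled players is exactly $\SDP(A)$ \cite{Tsirelson}. The same quantity is the maximal quantum value of a correlation Bell functional.

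\item If $A$ is one quarter of a graph Laplacian, then \eqref{eq:sdp} is the Goemans--Williamson relaxation of \emph{Max-Cut} \cite{GW}. For a general positive semidefinite $A$, it is Nesterov's relaxation of binary quadratic maximization \cite{Nesterov}.
\end{enumerate}

Let $N\coloneqq m+n$, and let $Z\coloneqq\nnz(A)+N$ be the size of the input. We ask whether \eqref{eq:sdp} can be solved to \emph{relative} error $\eps$ in time $Z\cdot\mathrm{poly}(\log N,1/\eps)$. For Laplacians the answer is known to be yes. For signed matrices, which are the case of interest in the first two problems, the question has to our knowledge remained open.

The obstacle is cancellation. Arora, Hazan, and Kale \cite{AHK} obtained relative error with a polynomial overhead in $N$. Lee and Padmanabhan \cite{LP} obtained the running time $\widetilde O(Z\eps^{-3.5})$, with additive error $\eps\sum_{i,j}|A[i,j]|$. For an $n\times n$ Hadamard matrix this sum is $n^2$, whereas $\SDP(A)=n^{3/2}$. Their bound then gives a constant relative error only after an overhead of $n^{7/4}$.

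We answer the question affirmatively. Let $C$ be the symmetric dilation of $A$. The dual of \eqref{eq:sdp} asks for positive weights $d$ of a given total that minimize the spectral norm of
\[
M(d)\coloneqq\Diag(d)^{-1/2}\,C\,\Diag(d)^{-1/2}.
\]
We replace the spectral norm by a Schatten $p$-norm with $p\approx\log(N)/\eps$. The logarithm of this norm is log-homogeneous in $d$, convex in the coordinates $\log d$, and its exponential satisfies a matching concavity bound in the coordinates $d^{-p}$. Neither property depends on the signs of the entries of $A$. Our algorithm repeats the step
\begin{equation}
\label{eq:intro-update}
u_t\approx M(d_t)_+^{p/2}z_t,\qquad d_{t+1}=(1-\eta)d_t+\eta\,u_t^2,
\end{equation}
where $z_t$ is a standard Gaussian vector, $M_+$ is the positive part of $M$, and the square is entrywise. The weights $d_t$ give the dual solution. The vectors $u_t$, placed side by side and normalized row by row, give the primal solution. Table~\ref{tab:comparison} compares the resulting guarantee with earlier ones.

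\begin{table}[tb]
\centering
\small
\begin{tabular}{llll}
\hline
Problem & Reference & Error & Running time\\
\hline
signed $A$ & interior-point methods, e.g.\ \cite{HRVW} & $\eps\SDP(A)$ & $\widetilde O(N^{\omega+1/2})$\\
 & Arora, Hazan, and Kale \cite{AHK} & $\eps\SDP(A)$ & $\widetilde O(N^{1.5}Z\eps^{-2.5})$\\
 & Lee and Padmanabhan \cite{LP} & $\eps\sum_{i,j}|A[i,j]|$ & $\widetilde O(Z\eps^{-3.5})$\\
 & \textbf{Theorem~\ref{thm:main}} & $\eps\SDP(A)$ & $\widetilde O(Z\eps^{-2})$\\
\hline
Max-Cut & Lee and Padmanabhan \cite{LP} & $\eps\SDP(A)$ & $\widetilde O(Z\eps^{-3.5})$\\
 & \textbf{Corollary~\ref{cor:psd}} & $\eps\SDP(A)$ & $\widetilde O(Z\eps^{-2})$\\
\hline
\end{tabular}
\caption{Guarantees for the program \eqref{eq:sdp}. Here $\omega$ is the exponent of matrix multiplication. The work \cite{AHK} also gives a bound for dense matrices that is at least cubic in $N$.}
\label{tab:comparison}
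\end{table}

The starting point of this work is the framework of Chu and Li \cite{CL} for the multiplicative gradient method (MGM). They showed that a log-homogeneous function whose curvature is bounded on both sides in terms of its own gradient can be minimized by multiplicative updates, in a number of steps that depends only logarithmically on the dimension. We take two ideas from them. One is to express the curvature bounds as convexity and concavity in different power coordinates. The other is to measure progress by a combination of a KL divergence and the objective gap.

Their method needs exact gradients, which here are diagonals of matrix powers, and they do not consider the program \eqref{eq:sdp}. Our contributions are the formulation of \eqref{eq:sdp} in these terms, an analysis that needs only one random vector per step and no bound on the entries of the gradient, and the recovery of a primal solution.

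\section{Related Work}
\label{sec:related}

Fast solvers for the Max-Cut relaxation go back to Klein and Lu \cite{KL}. Arora and Kale \cite{AK} reached nearly-linear time on regular graphs with matrix multiplicative weights, and Steurer \cite{Steurer} treated constraint satisfaction problems. The work of Lee and Padmanabhan \cite{LP} is the closest to ours in its guarantee. They allow arbitrary cost matrices and rescale each coordinate by an absolute row sum, which is where their additive error comes from. Our weights are learned by the algorithm and converge to near-optimal dual weights. Brand\~ao, Kueng, and Stilck Fran\c{c}a \cite{BKF} gave classical and quantum solvers with additive error proportional to $N\norm{A}$, which can exceed $\SDP(A)$ by a factor of order $N$.

The existence of good dual weights is the classical Grothendieck factorization. Tropp \cite{Tropp} computed such weights by minimizing a maximum eigenvalue with entropic mirror descent, using a number of iterations that is polynomial in the dimension. Low-rank nonconvex methods also come with guarantees \cite{MMMO}, again with iteration bounds that are polynomial in the dimension.

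Width-independent solvers give relative error for positive programs. They cover packing SDPs \cite{ALO}, and for packing and covering linear programs the dependence on $1/\eps$ has recently been made nearly linear \cite{DK}. These solvers require positive semidefinite or nonnegative data, and the dilation of a signed matrix is neither. A proposed extension to general covering SDPs \cite{JLLPT} carries an error notice from its authors.

Several ingredients of the update \eqref{eq:intro-update} have precedents. Sketching a matrix function by a single random vector was analyzed by Carmon, Duchi, Sidford, and Tian \cite{CDST}. Lindsey \cite{Lindsey} combined randomized diagonal estimates with a scaling iteration for an entropically regularized Max-Cut relaxation. Rank-one averaging steps appear in Frank--Wolfe methods for Max-Cut \cite{PGS}. The damped multiplicative step has the same form as the Soft-Bayes rule for portfolio selection \cite{OLL}. The curvature condition of \cite{CL} was itself modeled on the analysis of Lewis weights by Lee and Sidford \cite{LS}.

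\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

The $i$th entry of a vector $v$ is $v[i]$. Functions, products, and quotients of vectors act entrywise. We write $\norm{\cdot}$, $\norm{\cdot}_F$, and $\norm{\cdot}_p$ for the spectral, Frobenius, and Schatten norms of a matrix. For a symmetric matrix $M$, the matrix $M_+$ is obtained by replacing the negative eigenvalues by zero. For $K\succeq0$, we put $\norm{V}_K^2\coloneqq\Tr(V^\top KV)$.

For positive vectors, the generalized KL divergence is
\[
\KL(x\|y)\coloneqq\sum_i\Bigl(x[i]\log\frac{x[i]}{y[i]}-x[i]+y[i]\Bigr).
\]
It satisfies $\KL(x\|y)\ge\norm{\sqrt x-\sqrt y}_2^2$. The notation $\widetilde O$ hides powers of $\log(N/\eps)$. We count exact arithmetic operations, and a standard Gaussian variable can be drawn at unit cost.

\subsection{The Dual Program}

Put
\[
C\coloneqq\begin{pmatrix}0&A\\A^\top&0\end{pmatrix},\qquad\gamma\coloneqq2\SDP(A).
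\]
If the rows of $V$ are the unit vectors $a_1,\dots,a_m,b_1,\dots,b_n$, then $\Tr(V^\top CV)$ is twice their value in \eqref{eq:sdp}. By strong duality,
\begin{equation}
\label{eq:dual}
\gamma=\max\{\Tr(CX):X\succeq0,\ \diag(X)=\one\}=\min\{\norm{d}_1:\Diag(d)\succeq C\}.
\end{equation}
Every dual feasible $d$ is nonnegative, because $C$ has zero diagonal.

Conjugation by $\Diag(\one_m,-\one_n)$ maps $M(d)$ to $-M(d)$. Hence the spectrum of $M(d)$ is symmetric, and $\diag(M(d)_+^p)=\frac12\diag(M(d)^p)$ for even $p$. Since $\norm{M(d)}\,d$ is dual feasible, we also have
\begin{equation}
\label{eq:weak}
\norm{M(d)}\cdot\norm{d}_1\ge\gamma\qquad\text{for all }d\in\R^N_{++}.
\end{equation}

\section{Main Results}
\label{sec:main}

We first fix the scale of the input.

\begin{assumption}
\label{ass:scale}
The matrix satisfies $1/2\le\norm{A}_F\le1$, and $0<\eps\le10^{-4}$.
\end{assumption}

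Any nonzero matrix can be rescaled in this way. If $A$ is available only through products, the required estimate of $\norm{A}_F$ is obtained with high probability from $\norm{Az}_2^2$ for $O(\log N)$ Gaussian vectors $z$. Under Assumption~\ref{ass:scale},
\[
1\le\gamma\le N .
\]
For the lower bound, take orthonormal $b_j$, which gives $\SDP(A)\ge\norm{A}_F$. For the upper bound, use $\norm{C}\le1$ in \eqref{eq:dual}.

The parameters of the algorithm are
\begin{equation}
\label{eq:params}
\ell\coloneqq\log\frac N\eps,\quad
p\coloneqq2\Bigl\lceil\frac{4\ell}{\eps}\Bigr\rceil,\quad
\alpha\coloneqq\frac{\sqrt\eps}{100\ell},\quad
\eta\coloneqq\frac\alpha p,\quad
T\coloneqq\Bigl\lceil\frac{3\ell}{\eta}\Bigr\rceil .
\end{equation}
We minimize the penalized dual objective $\Phi$, where
\[
\Phi(d)\coloneqq\norm{d}_1+P(d),\qquad
P(d)\coloneqq\frac1p\Tr\bigl(M(d)_+^p\bigr),\qquad
q(d)\coloneqq\diag\bigl(M(d)_+^p\bigr).
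\]
The vector $q(d)$ equals $-d\,\nabla P(d)$ entrywise. Up to normalization, it is the conjugate variable of \cite{CL}. The following lemma is the only place where matrix inequalities are needed.

\begin{lemma}
\label{lem:tangent}
For all $d,d'\in\R^N_{++}$,
\[
P(d)+\Bigl\langle q(d),\log\frac d{d'}\Bigr\rangle
\;\le\;P(d')\;\le\;
\frac1p\Bigl\langle q(d),\Bigl(\frac d{d'}\Bigr)^{p}\Bigr\rangle .
\]
\end{lemma}

Appendix~\ref{app:tangent} contains the proof. The two sides are the tangent bounds of $P$ in the coordinates $\log d$ and $d^{-p}$. In the language of \cite{CL}, they correspond to the parameters $(\theta,\mu,L)=(-1,1,p+1)$ for the function $\log\norm{M(d)}_p$. The MGM of that paper would replace $d$ by a weighted geometric mean of $d$ and $q(d)$. We use an arithmetic mean, so that an unbiased estimate of $q(d)$ yields an unbiased step. The next lemma supplies a cheap and almost unbiased estimate.

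\begin{lemma}
\label{lem:poly}
There is an explicit polynomial $\pi$ of degree $O(\ell/\sqrt\eps)$ such that
\[
\bigl|\pi(x)^2-\max\{x,0\}^p\bigr|\le e^{-10\ell}\qquad\text{whenever }|x|\le1+\eps .
\]
\end{lemma}

The construction is given in Appendix~\ref{app:poly}.

\paragraph{The algorithm.}
Start from $d_0=2\cdot\one$. For $t=0,\dots,T-1$, draw an independent standard Gaussian vector $z_t\in\R^N$ and set
\begin{equation}
\label{eq:update}
u_t=\pi(M(d_t))\,z_t,\qquad d_{t+1}=(1-\eta)d_t+\eta\,u_t^2 .
\end{equation}
Let $w_t\coloneqq\eta(1-\eta)^{T-1-t}$, and form the $N\times(T+1)$ matrix
\[
U\coloneqq\Bigl[\sqrt{(1-\eta)^Td_0},\ \sqrt{w_0}\,u_0,\ \dots,\ \sqrt{w_{T-1}}\,u_{T-1}\Bigr].
\]
By \eqref{eq:update}, the squared row norms of $U$ are the entries of $d_T$. The \emph{primal output} is $V\coloneqq\Diag(d_T)^{-1/2}U$, whose rows are unit vectors. The \emph{dual output} is $\hat d\coloneqq(1+\eps)d_s$, where $s<T$ minimizes $\norm{d_s}_1$.

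\medskip
For the analysis, fix an optimal dual solution $d_\star$ of \eqref{eq:dual} and define
\begin{gather*}
d_\circ\coloneqq(1+\eps)d_\star+\frac\eps N\one,\qquad
\Psi(d)\coloneqq\KL(d\|d_\circ),\\
\Gamma(d)\coloneqq\Phi(d)-(1-\eps)\gamma,\qquad
\Omega(d)\coloneqq\Psi(d)+8\sqrt\eps\,\Gamma(d).
\end{gather*}
The gap $\Gamma$ is nonnegative, by Lemma~\ref{lem:basic} below. Call $d$ \emph{admissible} if $\Phi(d)\le e^{4\ell}$ and every entry of $d$ is at least $e^{-4\ell}$. We measure how far $d$ is from a fixed point by a truncated chi-square divergence,
\[
\chi(d)\coloneqq\sum_{i=1}^Nd[i]\,\frac{(R[i]-1)^2}{1+3\alpha R[i]},
\qquad
R\coloneqq\frac{\tilde q(d)}{d},\qquad
\tilde q(d)\coloneqq\diag\bigl(\pi(M(d))^2\bigr).
\]

The difficulty is that some ratios $R[i]$ may be polynomially large in $N$, so a single step may multiply a weight by a large factor. Such jumps increase $\Psi$, but they also decrease $\Phi$. On the other hand, $\Phi$ has curvature of order $p$ and is sensitive to the sampling noise, while $\Psi$ is not. The weight $8\sqrt\eps$ in $\Omega$ balances these two effects.

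\begin{lemma}
\label{lem:step}
Let $d$ be admissible, and let $d'$ be the result of one step of \eqref{eq:update} from $d$. Then
\begin{align}
\E\,\Phi(d')&\le\Phi(d)-\tfrac12\eta\,\chi(d)+13\eta\alpha\norm{d}_1,\label{eq:step-phi}\\
\E\KL(d'\|d)&\le5\eta^2\norm{d}_1+2\eta\sqrt\eps\,\chi(d),\label{eq:step-kl}\\
\E\,\Omega(d')&\le(1-\eta)\Omega(d)-\eta\bigl(\tfrac12\Gamma(d)+2\sqrt\eps\,\chi(d)\bigr)+5\eta\eps\gamma.\label{eq:step-omega}
\end{align}
\end{lemma}

We prove this in Appendix~\ref{app:step}. To iterate it, let $\cE_t$ be the event that $d_0,\dots,d_t$ are all admissible. For a random sequence $(Y_t)$, write
\[
\avg[Y_t]\coloneqq\sum_{t=0}^{T-1}w_t\,\E[1_{\cE_t}Y_t].
\]
We also define
\[
e_t\coloneqq u_t^\top\bigl((1+\eps)I-M(d_t)\bigr)u_t,
\]
which is nonnegative on $\cE_t$ and is small when $u_t$ lies near the top of the spectrum.

\begin{corollary}
\label{cor:avg}
The event $\cE_T$ has probability at least $1-e^{-2\ell}$. Moreover,
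\begin{gather*}
\E[1_{\cE_T}\Psi(d_T)]\le6\eps\gamma,\qquad
\avg[\Psi(d_t)]\le6\eps\gamma,\qquad
\avg[\Gamma(d_t)]\le12\eps\gamma,\\
\avg[\KL(d_{t+1}\|d_t)]\le7\eta\eps\gamma,\qquad
\avg[e_t]\le11\eps\gamma .
\end{gather*}
\end{corollary}

Appendix~\ref{app:avg} derives these bounds. It remains to control the primal output. Each $u_t$ is nearly a top eigenvector of a different matrix, and the final rescaling uses $d_T$ in place of $d_t$. The next lemma shows that the first-order errors caused by this mismatch telescope along the trajectory.

\begin{lemma}
\label{lem:primal}
On the event $\cE_T$,
\[
\gamma-\Tr(V^\top CV)\le50\eps\gamma+40\Psi(d_T)
+\sum_{t=0}^{T-1}w_t\Bigl(8e_t+\frac{36}\eta\KL(d_{t+1}\|d_t)+100\Psi(d_t)\Bigr).
\]
\end{lemma}

The proof, in Appendix~\ref{app:primal}, is deterministic. Together with Markov's inequality, the last two results give our main theorem.

\begin{theorem}
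\label{thm:main}
Under Assumption~\ref{ass:scale}, the algorithm uses $O(\eps^{-2}\ell^4)$ products with $A$ and $A^\top$, and $O(N\eps^{-2}\ell^4)$ further operations. It returns unit vectors $a_i,b_j$ of dimension $O(\eps^{-3/2}\ell^3)$ and weights $\hat d$. With probability at least $3/4$, we have $\Diag(\hat d)\succeq C$ and
\[
(1-10^4\eps)\SDP(A)\le\sum_{i,j}A[i,j]\ip{a_i}{b_j}\le\SDP(A)\le\tfrac12\norm{\hat d}_1\le(1+10^4\eps)\SDP(A).
\]
With $O(\log N)$ independent repetitions, the success probability becomes at least $1-1/N$.
\end{theorem}

The proof is completed in Appendix~\ref{app:main}. After rescaling $\eps$, the theorem solves \eqref{eq:sdp} to relative error $\eps$ in time $\widetilde O(Z\eps^{-2})$ for every real matrix.

\section{Applications}
\label{sec:applications}

The application to XOR games is immediate, since the quantum bias equals $\SDP(A)$. The other two problems of Section~\ref{sec:intro} need a rounding step.

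\subsection{Application to the Cut Norm}

Alon and Naor \cite{AN} round a solution of \eqref{eq:sdp} by Krivine's method \cite{Krivine}, which uses an infinite sum of tensor powers. Our vectors have polylogarithmic dimension when $\eps$ is fixed, so a finite truncation can be formed explicitly. The truncation error is again relative to $\SDP(A)$.

\begin{corollary}
\label{cor:cut}
Fix $\rho<\frac2\pi\log(1+\sqrt2)=0.561\ldots$. There is a randomized algorithm that runs in time $Z\cdot\mathrm{polylog}(N)$ and, with probability $1-O(1/N)$, finds signs $x,y$ and index sets $I,J$ such that
\[
x^\top Ay\ge\rho\norm{A}_{\infty\to1},\qquad
\Bigl|\sum_{i\in I,\,j\in J}A[i,j]\Bigr|\ge\rho\norm{A}_\square .
\]
The power of the logarithm depends on $\rho$.
\end{corollary}

See Appendix~\ref{app:cut} for the proof.

\begin{remark}
The algorithm consists of polylogarithmically many matrix-vector products and vector operations. It therefore has polylogarithmic parallel depth. It can also be run on a stream of the entries of $A$, with polylogarithmically many passes and $N\cdot\mathrm{polylog}(N)$ words of memory.
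\end{remark}

\subsubsection{Comparison with Existing Results}

The sampling algorithms of Frieze and Kannan \cite{FK} are very fast, but their error is $\eps mn$ for entries in $[-1,1]$. The solver of \cite{LP} followed by rounding has error $\eps\sum_{i,j}|A[i,j]|$. For fixed $\eps$, neither gives a constant ratio when the cut norm is much smaller than the total absolute weight. This is the typical situation for the difference between a graph and a good approximation of it. Corollary~\ref{cor:cut} keeps the ratio of \cite{AN} and removes the polynomial overhead of \cite{AHK}.

\subsection{Application to Max-Cut}

\begin{corollary}
\label{cor:psd}
Let $Q\in\R^{n\times n}$ be positive semidefinite. With high probability, the program $\max\{\Tr(QX):X\succeq0,\ \diag(X)=\one\}$ and its dual can be solved to relative error $\eps$ using $\widetilde O(\eps^{-2})$ products with $Q$ and $\widetilde O(n\eps^{-2})$ further operations. In particular, for a graph with nonnegative weights and edge set $E$, a cut of expected weight at least $0.878(1-\eps)$ times the maximum can be found in time $\widetilde O(|E|\eps^{-2})$.
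\end{corollary}

The short reduction is in Appendix~\ref{app:psd}.

\subsubsection{Comparison with Existing Results}

For a Laplacian, the sum of the absolute values of the entries is within a constant factor of the optimum. The guarantee of \cite{LP} is then relative, and Corollary~\ref{cor:psd} improves its running time by a factor of $\eps^{-3/2}$, up to logarithms. The corollary also applies when $Q$ is given implicitly, for example as $B^\top B$ with $B$ sparse.

\section{Discussion}
\label{sec:discussion}

We do not know whether the exponent $2$ is optimal. The algorithm draws $\widetilde O(\eps^{-3/2})$ vectors, each at the cost of $\widetilde O(\eps^{-1/2})$ products. The restriction $\eta p\lesssim\sqrt\eps$ comes only from the coordinates with very large ratios $R[i]$, and removing it would give the exponent $3/2$. We have not optimized the constants or analyzed finite-precision arithmetic.

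The theorem does not cover the maximization of $\Tr(QX)$ over unit-diagonal $X\succeq0$ for an indefinite $Q$ that is not bipartite. In that case only the largest eigenvalue of the rescaled matrix matters, and it is no longer a norm. It would also be interesting to treat the noncommutative Grothendieck program, in which the weights are matrices.

\section*{AI Disclosure}

This paper was produced by an AI system. The proofs have not been independently refereed or formally verified, and no numerical experiments were run. Statements about priority are to the best of our knowledge, and very recent preprints may be missing from the comparison.

\appendix

\section{Proofs of Main Results}

Assumption~\ref{ass:scale} and the choices \eqref{eq:params} give the following estimates, which we use without further comment:
\begin{gather*}
\ell\ge9,\qquad\alpha\le10^{-4},\qquad e^{-3\ell}\le\eta\le\alpha\eps,\qquad Ne^{-10\ell}\le\eta^3,\\
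8\ell/\eps\le p\le9\ell/\eps\le e^{2\ell},\qquad e^{7\ell}\le(1+\eps)^p\le e^{9\ell},\qquad(1-\eps)^p\le e^{-8\ell},\\
\eta T\le4\ell,\qquad e^{-4\ell}\le(1-\eta)^T\le e^{-3\ell},\qquad\tfrac12\le\textstyle\sum_{t<T}w_t\le1 .
\end{gather*}

\subsection{Proof of Lemma~\ref{lem:tangent}}
\label{app:tangent}

We use the Lieb--Thirring inequality.

\begin{lemma}[\cite{Araki}]
\label{lem:alt}
If $S,B\succeq0$ and $p\ge1$, then $\Tr((SBS)^p)\le\Tr(S^pB^pS^p)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tangent}]
Let $M=M(d)$, $H=\frac12\Diag(\log(d/d'))$, and $S=e^H$. Then $M(d')=SMS$. Recall that $P(\cdot)=\frac1{2p}\norm{M(\cdot)}_p^p$ and $q(d)=\frac12\diag(M^p)$.

For the lower bound, consider the entire function $\zeta\mapsto e^{\zeta H}Me^{\zeta H}$. Its Schatten $p$-norm depends only on the real part of $\zeta$, because $e^{\mathrm i\tau H}$ is unitary for real $\tau$. By Hadamard's three-lines theorem, the function
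\[
h(t)=\frac1{2p}\norm{e^{tH}Me^{tH}}_p^p=\frac1{2p}\Tr\bigl((e^{tH}Me^{tH})^p\bigr)
\]
is log-convex on $\R$, and hence convex. We have $h(0)=P(d)$, $h(1)=P(d')$, and
\[
h'(0)=\Tr(HM^p)=\ip{q(d)}{\log(d/d')}.
\]
The inequality $h(1)\ge h(0)+h'(0)$ is the claim.

For the upper bound, write $M=|M|^{1/2}W|M|^{1/2}$ with $W$ orthogonal. H\"older's inequality gives
\[
\norm{SMS}_p\le\norm{S|M|^{1/2}}_{2p}\,\norm{|M|^{1/2}S}_{2p}=\norm{S|M|S}_p .
\]
By Lemma~\ref{lem:alt}, and since $p$ is even,
\[
\norm{SMS}_p^p\le\Tr(S^{2p}M^p)=2\ip{q(d)}{(d/d')^p}.
\]
Dividing by $2p$ finishes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:poly}}
\label{app:poly}

We need the Chebyshev approximation of monomials.

\begin{lemma}[{\cite[Theorem~3.3]{SV}}]
\label{lem:cheb}
For positive integers $k$ and $j$, there is an explicit polynomial of degree at most $j$ that differs from $x^k$ by at most $2e^{-j^2/(2k)}$ on $[-1,1]$.
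\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Let $k=p/2$. Lemma~\ref{lem:cheb} gives a polynomial $\varphi$ of degree $O(\sqrt{k\ell})=O(\ell/\sqrt\eps)$ with $|\varphi(x)-x^k|\le\frac12e^{-20\ell}$ on $[-1,1]$.

Let $j=\lceil168\ell\rceil$. Let $\sigma(x)$ be the probability that more than half of $j$ independent trials succeed, when each succeeds with probability $(1+x)/2$. This is a polynomial of degree at most $j$ with values in $[0,1]$ on $[-1,1]$. By Hoeffding's inequality, $\sigma$ is within $e^{-j/8}\le e^{-21\ell}$ of $1$ on $[\frac12,1]$, and within the same distance of $0$ on $[-1,-\frac12]$. On $[-\frac12,\frac12]$ we have $|x|^k\le2^{-k}\le e^{-21\ell}$. Therefore
\[
|\sigma(x)\varphi(x)-\max\{x,0\}^k|\le e^{-20\ell}\qquad\text{on }[-1,1].
\]

Set $\pi(x)=(1+\eps)^k(\sigma\varphi)(x/(1+\eps))$, and note that $(1+\eps)^k\le e^{4.5\ell}$. For $|x|\le1+\eps$, the value $\pi(x)$ is within $e^{-15\ell}$ of $\max\{x,0\}^k$. The squares then differ by at most $e^{-15\ell}(2e^{4.5\ell}+1)\le e^{-10\ell}$.
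\end{proof}

\subsection{Proof of Lemma~\ref{lem:step}}
\label{app:step}

We first collect some elementary bounds.

\begin{lemma}
\label{lem:basic}
The following hold.
\begin{enumerate}
\item If $\Phi(d)\le e^{4\ell}$, then $\norm{M(d)}\le1+\eps$ and $\norm{d}_1\ge(1-\eps)\gamma\ge\frac12$. Moreover, $\Gamma(d)\ge0$ for every $d\in\R^N_{++}$.
\item We have $\norm{M(d_\circ)}\le1$, $\gamma\le\norm{d_\circ}_1\le(1+2\eps)\gamma$, and $\Phi(d_\circ)\le(1+3\eps)\gamma$. The entries of $d_\circ$ lie in $[e^{-\ell},e^\ell]$.
\item We have $\Phi(d_0)\le3N$ and $\Omega(d_0)\le3N\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Phi(d)\le e^{4\ell}$, then $\norm{M(d)}^p\le pP(d)\le e^{6\ell}\le(1+\eps)^p$. The bound on $\norm{d}_1$ follows from \eqref{eq:weak}, and it gives $\Gamma(d)\ge0$. If $\Phi(d)>e^{4\ell}$, then $\Phi(d)\ge N\ge\gamma$.

Next, $\Diag(d_\circ)\succeq(1+\eps)C$, so $\norm{M(d_\circ)}\le1/(1+\eps)$ and $P(d_\circ)\le Ne^{-7\ell}\le\eps$. Also $\norm{d_\circ}_1=(1+\eps)\gamma+\eps$. The second item follows from $1\le\gamma\le N$.

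Finally, $\norm{M(d_0)}\le\frac12$ gives $\Phi(d_0)\le3N$. The lower bound on the entries of $d_\circ$ gives $\Psi(d_0)\le2N\ell+\norm{d_\circ}_1\le2N\ell+2N$. Hence $\Omega(d_0)\le2N\ell+3N\le3N\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $q=q(d)$ and $\tilde q=\tilde q(d)$. Lemmas~\ref{lem:poly} and~\ref{lem:basic} give
\begin{equation}
\label{eq:bias}
\norm{\tilde q-q}_1\le Ne^{-10\ell}\le\eta^3 .
\end{equation}
Let $a=u^2/d$, so that $d'=d\,(1-\eta+\eta a)$. Each $u[i]$ is a centered Gaussian variable of variance $\tilde q[i]$. Hence $\E a=R$ and $\E a^2=3R^2$ entrywise. We use nothing about the joint law of the coordinates, and we omit the index $i$ in scalar computations.

\medskip\noindent\emph{Proof of \eqref{eq:step-phi}.}
Let $\kappa=1/(1-\alpha)\le3/2$. We have $1-\eta+\eta a\ge(1-\eta)(1+\eta a)$ and $\eta p=\alpha$. Bernoulli's inequality then gives
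\[
(1-\eta+\eta a)^{-p}-1\le\frac{\kappa}{1+\alpha a}-1=\alpha\kappa\Bigl(1-\frac a{1+\alpha a}\Bigr).
\]
Since $P(d)=\norm{q}_1/p$, the upper bound in Lemma~\ref{lem:tangent} yields
\[
P(d')-P(d)\le\eta\kappa\Bigl\langle q,\ \one-\frac a{1+\alpha a}\Bigr\rangle .
\]
The entries of the second vector are at most $1/\alpha$ in absolute value. By \eqref{eq:bias}, replacing $q$ by $\tilde q=dR$ changes the right-hand side by at most $\kappa\eta^4/\alpha\le\eta\alpha\norm{d}_1$. The Cauchy--Schwarz inequality gives, for $R>0$,
\[
\E\frac a{1+\alpha a}\ge\frac{(\E a)^2}{\E[a(1+\alpha a)]}=\frac R{1+3\alpha R},
\]
and the resulting bound is trivial for $R=0$. Adding $\E\norm{d'}_1-\norm{d}_1=\eta\ip{d}{R-\one}$, we obtain
\[
\E\,\Phi(d')-\Phi(d)\le\eta\sum_id[i]\,\psi(R[i])+\eta\alpha\norm{d}_1,
\qquad
\psi(R)=R-1+\kappa R-\frac{\kappa R^2}{1+3\alpha R}.
\]
Using $\kappa=1+\kappa\alpha$ and then $R^2\le2(R-1)^2+2$, we find
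\begin{align*}
(1+3\alpha R)\,\psi(R)
&=-(R-1)^2+\alpha(\kappa-3)R+\alpha(3+2\kappa)R^2\\
&\le-(R-1)^2+6\alpha R^2
\;\le\;-\tfrac12(R-1)^2+12\alpha .
\end{align*}
This proves \eqref{eq:step-phi}.

\medskip\noindent\emph{Proof of \eqref{eq:step-kl}.}
We have $\KL(d'\|d)=\sum_id[i]\,h(\delta[i])$, where $\delta=\eta(a-1)$ and $h(\delta)=(1+\delta)\log(1+\delta)-\delta$. From $\log(1+\delta)\le\delta$ we get both $h(\delta)\le\delta^2$ and $h(\delta)\le\delta\log(1+\delta)$. Let $c=(R-1)^2/(1+3\alpha R)$.

If $R\le1/\alpha$, then $(R-1)^2\le4c$, and
\[
\E h(\delta)\le\eta^2\bigl((R-1)^2+2R^2\bigr)\le\eta^2\bigl(5(R-1)^2+4\bigr)\le\eta^2(20c+4).
\]

Now let $R>1/\alpha$, so that $c\ge(R/2)^2/(4\alpha R)=R/(16\alpha)$. Treating $\delta<0$ and $\delta\ge0$ separately gives $h(\delta)\le\eta^2+\eta a\log(1+\eta a)$. Jensen's inequality for the probability measure with density $a/R$ gives
\[
\E[a\log(1+\eta a)]\le R\log(1+3\eta R).
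\]
By admissibility, $R\le(pe^{4\ell}+1)e^{4\ell}\le2e^{10\ell}$, so the logarithm is at most $10\ell$. Hence
\[
\E h(\delta)\le\eta^2+160\,\eta\alpha\ell\,c=\eta^2+1.6\,\eta\sqrt\eps\,c .
\]
In both cases $\E h(\delta)\le5\eta^2+2\eta\sqrt\eps\,c$, which proves \eqref{eq:step-kl}.

\medskip\noindent\emph{Proof of \eqref{eq:step-omega}.}
Let $y=\log(d/d_\circ)$. Admissibility and Lemma~\ref{lem:basic} give $\norm{y}_\infty\le5\ell$. The three-point identity reads
\[
\Psi(d')=\Psi(d)+\ip{d'-d}{y}+\KL(d'\|d).
\]
We have $\E(d'-d)=\eta(\tilde q-d)$, and $|\ip{\tilde q-q}{y}|\le5\ell\eta^3\le\eta$ by \eqref{eq:bias}. The lower bound in Lemma~\ref{lem:tangent} and the definition of $\Psi$ give
\[
\ip qy\le P(d_\circ)-P(d),\qquad\ip dy=\Psi(d)+\norm{d}_1-\norm{d_\circ}_1 .
\]
Consequently,
\[
\E\,\Psi(d')\le(1-\eta)\Psi(d)+\eta\bigl(\Phi(d_\circ)-\Phi(d)\bigr)+\E\KL(d'\|d)+\eta^2 .
\]
Insert \eqref{eq:step-kl} and add $8\sqrt\eps$ times \eqref{eq:step-phi}. Since $\frac12\le\norm{d}_1\le\Phi(d)$, the error terms total at most
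\[
\eta\bigl(7\eta+104\sqrt\eps\,\alpha\bigr)\norm{d}_1\le\eta\eps\,\Phi(d).
\]
Therefore
\[
\E\,\Omega(d')\le\Omega(d)-\eta\Psi(d)-2\eta\sqrt\eps\,\chi(d)+\eta\bigl(\Phi(d_\circ)-(1-\eps)\Phi(d)\bigr).
\]
By Lemma~\ref{lem:basic}, the last bracket is at most $5\eps\gamma-(1-\eps)\Gamma(d)$. As $1-\eps\ge8\sqrt\eps+\frac12$ and $\Gamma(d)\ge0$, the inequality \eqref{eq:step-omega} follows.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:avg}}
\label{app:avg}

\begin{proof}
For $t\le T$, every entry of $d_t$ is at least $2(1-\eta)^T\ge e^{-4\ell}$. Admissibility can therefore fail only through $\Phi$. Let $\tau$ be the first time at which $\Phi(d_t)>e^{4\ell}$. Applying \eqref{eq:step-phi} to the stopped process gives
\[
\E\,\Phi(d_{\min\{T,\tau\}})\le(1+13\eta\alpha)^T\Phi(d_0)\le3Ne^{52\alpha\ell}\le4N .
\]
By Markov's inequality, $\tau\le T$ has probability at most $4Ne^{-4\ell}\le e^{-2\ell}$.

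Let $\omega_t=\E[1_{\cE_t}\Omega(d_t)]$. Since $\Omega\ge0$ and $\cE_{t+1}\subseteq\cE_t$, the inequality \eqref{eq:step-omega} gives
\[
\omega_{t+1}+\eta\,\E\bigl[1_{\cE_t}\bigl(\tfrac12\Gamma(d_t)+2\sqrt\eps\,\chi(d_t)\bigr)\bigr]\le(1-\eta)\omega_t+5\eta\eps\gamma .
\]
Unrolling this recursion and using $\omega_0\le3N\ell$, we get
\[
\omega_T+\tfrac12\avg[\Gamma(d_t)]+2\sqrt\eps\,\avg[\chi(d_t)]\le3N\ell e^{-3\ell}+5\eps\gamma\le6\eps\gamma .
\]
The recursion also gives $\omega_t\le(1-\eta)^t\omega_0+5\eps\gamma$, so
\[
\avg[\Psi(d_t)]\le\eta T(1-\eta)^{T-1}\omega_0+5\eps\gamma\le15N\ell^2e^{-3\ell}+5\eps\gamma\le6\eps\gamma .
\]
This proves the first three bounds. It also shows that
\[
\avg[\chi(d_t)]\le3\sqrt\eps\,\gamma,\qquad\avg[\norm{d_t}_1]\le\gamma+\avg[\Gamma(d_t)]\le2\gamma .
\]
Then \eqref{eq:step-kl} yields $\avg[\KL(d_{t+1}\|d_t)]\le10\eta^2\gamma+6\eta\eps\gamma\le7\eta\eps\gamma$.

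For the last bound, note that $(R-1)^2/(1+3\alpha R)\ge R/3$ whenever $R\ge2$. Hence $\norm{\tilde q(d)}_1\le2\norm{d}_1+3\chi(d)$, and $\avg[\norm{\tilde q(d_t)}_1]\le5\gamma$. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $M(d_t)$. The conditional expectation of $e_t$ given the past is
\[
\sum_{k=1}^N\pi(\lambda_k)^2(1+\eps-\lambda_k).
\]
On $\cE_t$, the eigenvalues $\lambda_k\ge1-\eps$ contribute at most $2\eps\norm{\tilde q(d_t)}_1$. Every other eigenvalue has $\pi(\lambda_k)^2\le2e^{-8\ell}$ by Lemma~\ref{lem:poly}, so together they contribute at most $6Ne^{-8\ell}\le\eps$. It follows that $\avg[e_t]\le11\eps\gamma$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:primal}}
\label{app:primal}

The argument rests on Lemmas~\ref{lem:transfer} and~\ref{lem:telescope}. The first replaces the moving matrix $M(d_t)$ by the fixed matrix $M(d_\circ)$, and the second sums the resulting errors. Both involve the functions
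\[
s(r)\coloneqq\frac{1-r}{1+r},\qquad g(r)\coloneqq4s(r)+16s(r)^2,\qquad r>0 .
\]
We write $D_\circ=\Diag(d_\circ)$ and $K=D_\circ-C$. By Lemma~\ref{lem:basic}, $0\preceq K\preceq2D_\circ$.

\begin{lemma}
\label{lem:transfer}
If $\norm{M(d)}\le1+\eps$, then every $u\in\R^N$ satisfies
\[
\norm{D_\circ^{-1/2}u}_K^2\le4u^\top\bigl((1+\eps)I-M(d)\bigr)u+\ip{u^2}{g(d/d_\circ)} .
\]
\end{lemma}

\begin{proof}
Let $D=\Diag(d)$, $\bar d=(d+d_\circ)/2$, and $s=s(d/d_\circ)$. Then $d_\circ=\bar d(1+s)$ and $d=\bar d(1-s)$. Define
\[
v=u/\sqrt{d_\circ},\qquad\bar x=u/\sqrt{\bar d},\qquad x=u/\sqrt d,\qquad K'=(1+\eps)D-C .
\]
We have $0\preceq K'\preceq3D$ and $\norm{x}_{K'}^2=u^\top((1+\eps)I-M(d))u$. Since $|1-\sqrt{1\pm s}|\le|s|$,
\[
\norm{v-\bar x}_K^2\le2\ip{u^2}{s^2},\qquad\norm{x-\bar x}_{K'}^2\le3\ip{u^2}{s^2}.
\]
Also $K\preceq K'+D_\circ-D$, so $\norm{\bar x}_K^2\le\norm{\bar x}_{K'}^2+2\ip{u^2}{s}$. Using the triangle inequality twice, we get
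\begin{align*}
\norm{v}_K^2
&\le2\norm{\bar x}_K^2+4\ip{u^2}{s^2}\\
&\le2\norm{\bar x}_{K'}^2+4\ip{u^2}{s}+4\ip{u^2}{s^2}\\
&\le4\norm{x}_{K'}^2+4\ip{u^2}{s}+16\ip{u^2}{s^2}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}
\label{lem:telescope}
On the event $\cE_T$,
\[
\sum_{t<T}w_t\ip{u_t^2}{g(d_t/d_\circ)}\le24\eps\gamma+18\Psi(d_T)+\sum_{t<T}w_t\Bigl(\frac{18}\eta\KL(d_{t+1}\|d_t)+50\Psi(d_t)\Bigr).
\]
\end{lemma}

\begin{proof}
Define
\[
G(d)=\sum_id_\circ[i]\int_1^{d[i]/d_\circ[i]}g(r)\,\mathrm dr,
\]
so that $\nabla G(d)=g(d/d_\circ)$. We have
\[
|rg'(r)|=|4+32s(r)|\,\frac{2r}{(1+r)^2}\le18 .
\]
Thus the Hessian of $G$ lies between $\pm18\Diag(1/d)$. Since $\Diag(1/d)$ is the Hessian of the negative entropy,
\begin{equation}
\label{eq:G}
|G(d')-G(d)-\ip{\nabla G(d)}{d'-d}|\le18\KL(d'\|d).
\end{equation}
Both $G$ and $\nabla G$ vanish at $d_\circ$, so \eqref{eq:G} also gives $|G|\le18\Psi$.

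Write $g_t=g(d_t/d_\circ)$. The update gives $u_t^2=d_t+(d_{t+1}-d_t)/\eta$, so \eqref{eq:G} implies
\begin{equation}
\label{eq:one}
\ip{u_t^2}{g_t}\le\ip{d_t}{g_t}+\frac{G(d_{t+1})-G(d_t)}\eta+\frac{18}\eta\KL(d_{t+1}\|d_t).
\end{equation}

To bound the first term, let $d=d_t$, and let $\bar d$ and $s$ be as in the previous proof. By Lemma~\ref{lem:basic},
\[
\ip ds=\ip{\bar d}{s-s^2}\le\ip{\bar d}{s}=\tfrac12\bigl(\norm{d_\circ}_1-\norm{d}_1\bigr)\le\tfrac32\eps\gamma .
\]
Moreover,
\[
\ip d{s^2}\le\sum_i\frac{(d[i]-d_\circ[i])^2}{d[i]+d_\circ[i]}\le2\norm{\sqrt d-\sqrt{d_\circ}}_2^2\le2\Psi(d).
\]
Hence $\ip{d_t}{g_t}\le6\eps\gamma+32\Psi(d_t)$.

For the second term, summation by parts gives
\begin{align*}
\sum_{t<T}\frac{w_t}\eta\bigl(G(d_{t+1})-G(d_t)\bigr)
&=G(d_T)-(1-\eta)^TG(d_0)-\sum_{t<T}w_tG(d_t)\\
&\le18\Bigl(\Psi(d_T)+\eps\gamma+\sum_{t<T}w_t\Psi(d_t)\Bigr),
\end{align*}
where we used $(1-\eta)^T\Psi(d_0)\le3N\ell e^{-3\ell}\le\eps\gamma$. Multiplying \eqref{eq:one} by $w_t$ and summing over $t$ proves the lemma.
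\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:primal}]
The rows of $V$ are unit vectors, so
\[
\Tr(V^\top CV)=\norm{d_\circ}_1-\norm{V}_K^2\ge\gamma-\norm{V}_K^2 .
\]
Since $U=\Diag(d_T)^{1/2}V$,
\[
\norm{V-D_\circ^{-1/2}U}_K^2\le2\norm{D_\circ^{1/2}V-U}_F^2=2\norm{\sqrt{d_\circ}-\sqrt{d_T}}_2^2\le2\Psi(d_T).
\]
It follows that
\[
\gamma-\Tr(V^\top CV)\le2\norm{D_\circ^{-1/2}U}_K^2+4\Psi(d_T).
\]
The first column of $U$ contributes at most $2(1-\eta)^T\norm{d_0}_1\le\eps\gamma$ to $\norm{D_\circ^{-1/2}U}_K^2$. On $\cE_T$, Lemma~\ref{lem:transfer} applies to each remaining column, and so
\[
\norm{D_\circ^{-1/2}U}_K^2\le\eps\gamma+\sum_{t<T}w_t\bigl(4e_t+\ip{u_t^2}{g(d_t/d_\circ)}\bigr).
\]
Substituting the bound of Lemma~\ref{lem:telescope} gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{app:main}

\begin{proof}
There are $T=O(\ell^3\eps^{-3/2})$ iterations. Each applies $M(d_t)$ to a vector $O(\ell/\sqrt\eps)$ times. One application takes one product with $A$, one with $A^\top$, and $O(N)$ further operations. The coefficients of $\pi$ are computed once, at a cost of lower order. This gives the stated complexity.

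The deficit $\gamma-\Tr(V^\top CV)$ is nonnegative, because $VV^\top$ is primal feasible. Every term in Lemma~\ref{lem:primal} is nonnegative on the corresponding event $\cE_t\supseteq\cE_T$. Corollary~\ref{cor:avg} therefore gives
\[
\E\bigl[1_{\cE_T}\bigl(\gamma-\Tr(V^\top CV)\bigr)\bigr]\le(50+240+88+252+600)\eps\gamma=1230\eps\gamma .
\]
The probability that $\cE_T$ holds and the deficit exceeds $10^4\eps\gamma$ is thus at most $0.123$.

On $\cE_T$, Lemma~\ref{lem:basic} shows that $\hat d$ is dual feasible. Since $\sum_tw_t\ge\frac12$,
\[
\min_{t<T}\norm{d_t}_1\le(1-\eps)\gamma+2\sum_{t<T}w_t\Gamma(d_t).
\]
By Corollary~\ref{cor:avg}, the probability that $\cE_T$ holds and the sum exceeds $120\eps\gamma$ is at most $0.1$. When the sum is at most $120\eps\gamma$,
\[
\norm{\hat d}_1\le(1+\eps)(1+239\eps)\gamma\le(1+10^4\eps)\gamma .
\]
The total failure probability is at most $0.223+e^{-2\ell}<\frac14$.

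To amplify the success probability, perform $k=\lceil\log_2N\rceil+1$ independent runs. Keep the primal output of largest value and the dual output of smallest sum. Each primal value is evaluated with $T+1$ products. All dual outputs are feasible except with probability $ke^{-2\ell}$, and some run succeeds except with probability $4^{-k}$. These two probabilities sum to at most $1/N$.
\end{proof}

\section{Proofs for the Applications}

\subsection{Proof of Corollary~\ref{cor:cut}}
\label{app:cut}

We use a truncated form of Krivine's rounding \cite{Krivine,AN}.

\begin{lemma}
\label{lem:round}
For every $0<\rho'<\frac2\pi\log(1+\sqrt2)$ there is an integer $r$ with the following property. Given unit vectors in $\R^k$ whose value in \eqref{eq:sdp} is at least $(1-1/r)\SDP(A)$, one can sample signs $x,y$ with $\E[x^\top Ay]\ge\rho'\SDP(A)$ in time $O_r(Nk^r)$.
\end{lemma}

\begin{proof}
Choose $c$ with $\pi\rho'/2<c<\log(1+\sqrt2)$, so that $\sinh c<1$. Let $f_r(t)=\sum_{h\le r}c_ht^h$ be the Taylor polynomial of $\sin(ct)$ of degree $r$, and put $\beta=(1-\sum_h|c_h|)^{1/2}$. The vectors
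\[
a_i'=\Bigl(\bigoplus_{h\le r}\mathrm{sign}(c_h)\sqrt{|c_h|}\,a_i^{\otimes h},\ \beta,\ 0\Bigr),\qquad
b_j'=\Bigl(\bigoplus_{h\le r}\sqrt{|c_h|}\,b_j^{\otimes h},\ 0,\ \beta\Bigr)
\]
are unit vectors of dimension $O_r(k^r)$, and $\ip{a_i'}{b_j'}=f_r(\ip{a_i}{b_j})$. Let $x[i]$ and $y[j]$ be the signs of their inner products with a common Gaussian vector. Grothendieck's identity gives
\[
\E\bigl[x[i]y[j]\bigr]=\frac2\pi\arcsin f_r(\ip{a_i}{b_j}).
\]

Give power series the submultiplicative norm equal to the sum of the absolute values of their coefficients. Both $f_r$ and $\sin(ct)$ lie in the ball of radius $\sinh c$, and their distance tends to zero as $r\to\infty$. The Taylor coefficients of $\arcsin$ are nonnegative, so composition with $\arcsin$ is Lipschitz on this ball, with constant $(1-\sinh^2c)^{-1/2}$. Hence $\arcsin f_r(t)-ct$ is a power series whose norm $\xi_r$ tends to zero.

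Tensor powers of unit vectors are unit vectors, so
\[
\Bigl|\sum_{i,j}A[i,j]\ip{a_i}{b_j}^h\Bigr|\le\SDP(A)\qquad\text{for every }h.
\]
Therefore
\[
\E[x^\top Ay]\ge\frac2\pi\bigl(c(1-1/r)-\xi_r\bigr)\SDP(A),
\]
which is at least $\rho'\SDP(A)$ for large $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
Fix a positive $\rho'$ strictly between $\rho$ and $\frac2\pi\log(1+\sqrt2)$, and let $r$ be as in Lemma~\ref{lem:round}. Theorem~\ref{thm:main} with $\eps=10^{-4}/r$ supplies the required vectors, in dimension $O(\log^3N)$. Since $x^\top Ay\le\SDP(A)$ always, Markov's inequality shows that each rounding satisfies
\[
x^\top Ay\ge\rho\SDP(A)\ge\rho\norm{A}_{\infty\to1}
\]
with probability at least $(\rho'-\rho)/(1-\rho)$. We keep the best of $O(\log N)$ roundings.

For the cut norm we use the padding of \cite{AN}. Let
\[
\tilde A=\begin{bmatrix}I_m&-\one_m\end{bmatrix}^\top A\begin{bmatrix}I_n&-\one_n\end{bmatrix},
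\]
which has at most $Z+1$ nonzero entries. Given sign vectors $x$ and $y$ for $\tilde A$, flip each of them if necessary so that its last entry is $-1$. Let $I$ and $J$ be the positions of the entries $+1$. Then
\[
|x^\top\tilde Ay|=4\Bigl|\sum_{i\in I,\,j\in J}A[i,j]\Bigr| .
\]
Every pair $(I,J)$ arises in this way, so $\norm{\tilde A}_{\infty\to1}=4\norm{A}_\square$. Applying the first part to $\tilde A$ completes the proof.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:psd}}
\label{app:psd}

\begin{proof}
Let $V_1$ and $V_2$ be matrices with unit rows. Since $Q\succeq0$,
\[
\Tr(V_1^\top QV_2)\le\max\{\Tr(V_1^\top QV_1),\ \Tr(V_2^\top QV_2)\}.
\]
Hence the value of the symmetric program equals $\SDP(Q)$. Run the algorithm with $A=Q$ and keep the better of the two families of vectors. Its value is at least the bilinear value guaranteed by Theorem~\ref{thm:main}.

For the dual, split the output as $\hat d=(\hat d_1,\hat d_2)$. Testing $\Diag(\hat d)\succeq C$ on vectors of the form $(x,x)$ shows that $\frac12\Diag(\hat d_1+\hat d_2)\succeq Q$. This dual solution has value $\frac12\norm{\hat d}_1$.

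For Max-Cut, discard isolated vertices and let $Q$ be one quarter of the Laplacian. A product with $Q$ takes $O(|E|)$ operations. Rounding by a random hyperplane gives a cut whose expected weight is at least $0.878$ times the value of the vectors \cite{GW}. With $O(\log(1/\eps))$ repetitions, the failure probability of the solver reduces this expectation by a relative amount of at most $\eps$. Rescaling $\eps$ gives the claim.
\end{proof}

\end{document}
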